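\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{mainThm}{Theorem}
\renewcommand{\themainThm}{\Roman{mainThm}}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Assump}[Thm]{Assumption}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Sh}{\mathbf{Sh}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rank}}
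\newcommand{\qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\fpbar}{\overline{\mathbb{F}}_p}

\title[Galois representations for Shimura varieties of Hodge type]{Galois representations for the cohomology of Shimura varieties of Hodge type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach Galois representations to all Hecke eigenclasses, torsion or not, in the cohomology of every proper Shimura variety of Hodge type. The characteristic polynomials of Frobenius are the Hecke polynomials of Blasius--Rogawski. In particular, we construct spin and half-spin representations without the Steinberg hypothesis of Kret--Shin. The proof is independent of the type of the group and makes no use of the endoscopic classification. It applies to non-proper Shimura varieties as well, granting the stabilization of the untwisted trace formula.
\end{abstract}

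\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(\G,\mathsf X)$ be a Shimura datum with reflex field $\E$. Its Hodge cocharacter $\mu$ determines a representation $r_\mu$ of the $L$-group of $\G_\E$. Langlands and Kottwitz \cite{KotAA} predict that the cohomology of the Shimura variety is built from representations $r_\mu\circ\phi$ of $\Gal_\E$, where $\phi$ runs over global Langlands parameters.

For data of Hodge type, Daniels, van Hoften, Kim and Zhang \cite{DHKZ} use their Igusa stacks to prove a form of this prediction at one place of $\E$ at a time. For example, they recover the congruence relation of Blasius--Rogawski \cite{BR}, first proved in this generality by Wu \cite{Wu}: at a good place $v$, Frobenius is a root of a polynomial $H_v(X)$ whose coefficients are Hecke operators. A global question remains. Given a system of Hecke eigenvalues, are the $H_v(X)$ the characteristic polynomials of a single representation of $\Gal_\E$? One cannot simply take the corresponding part of the cohomology. It carries unknown multiplicities, and for endoscopic eigensystems it should contain only some constituents of $r_\mu\circ\phi$.

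\begin{MainTheorem}[Corollary \ref{Cor:Eigen}]
Suppose that $(\G,\mathsf X)$ is of Hodge type and that its Shimura varieties are proper. For every prime $p$ and every system of Hecke eigenvalues in their $p$-adic or mod $p$ cohomology, there is a representation of $\Gal_\E$ of dimension $\dim r_\mu$ whose characteristic polynomials of Frobenius are the Hecke polynomials.
\end{MainTheorem}

\subsection{Main results}
Let $(\G,\mathsf X)$ be of Hodge type, and put $d=\dim\mathsf X$ and $n=\dim r_\mu$. Let $p$ be any prime. Let $K^p\subset\G(\A_f^p)$ be a compact open subgroup which lies, for some Hodge embedding, in a principal congruence subgroup of level at least $3$. Let $S$ be a finite set of primes containing $2$, $p$ and the primes where $K^p$ is not hyperspecial. We write $\T^S$ for the spherical Hecke algebra away from $S$ over $\Z_p$. It acts on the completed cohomology groups
\[
\widetilde H^i_c(\Z/p^m)=\varinjlim_{K_p}H^i_c(\Sh_{K_pK^p,\overline\E},\Z/p^m).
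\]
Let $\T(K^p)$ be the inverse limit of the images of $\T^S$ in $\mathrm{End}(N)$, where $N$ runs over the finite $\T^S$-submodules of $\bigoplus_{i,m}\widetilde H^i_c(\Z/p^m)$. We work throughout under the following assumption, which enters only in Lemma \ref{Lem:Hodge}.

\begin{Assump}\label{Assump}
Either the Shimura varieties $\Sh_K$ are proper, or Arthur's stabilization \cite{Art} of the untwisted trace formula holds for $\G$.
\end{Assump}

Arthur's theorem depends on the weighted fundamental lemma. In the proper case our results are unconditional.

\begin{mainThm}\label{Thm:Det}
There is a unique continuous $n$-dimensional determinant $D$ of $\Gal_{\E,S}$ with values in $\T(K^p)$ such that
\[
D(X-\Frob_v)=H_v(X)
\]
for every place $v$ of $\E$ not above $S$.
\end{mainThm}

Determinants are meant in the sense of Chenevier \cite{Che}. There is no condition on $\G_{\Q_p}$, no localization at a maximal ideal, and no nilpotent ideal.

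\begin{Cor}\label{Cor:Eigen}
Let $L\in\{\fpbar,\qpbar\}$, let $K=K_pK^p$, and let $V$ be a continuous finite-dimensional representation of $K_p$ over $L$. Suppose that $x\colon\T^S\to L$ occurs in $H^i_c(\Sh_{K,\overline\E},V)$ for some $i$. Then there is a continuous semisimple representation
\[
\rho_x\colon\Gal_{\E,S}\to\GL_n(L)
\]
with $\det(X-\rho_x(\Frob_v))=x(H_v)$ for all $v$ not above $S$. The same holds if $L=\qpbar$ and $x$ occurs in the global sections of an automorphic vector bundle of any weight.
\end{Cor}

Our second theorem compares $\rho_x$ with the Galois action on the cohomology. We call two eigensystems \emph{nearly equivalent} if they agree at almost all primes. For a finite-dimensional $\T^S$-module $N$, let $N_{[x]}$ be the sum of the generalized eigenspaces of the eigensystems nearly equivalent to $x$.

\begin{mainThm}\label{Thm:Euler}
Let $K_p$ be a pro-$p$ group, put $H^i=H^i_c(\Sh_{K,\overline\E},\fpbar)$, and suppose that $x$ occurs in some $H^i$. Then
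\[
n\sum_i(-1)^i\bigl[H^i_{[x]}\bigr]=\Bigl(\sum_i(-1)^i\dim H^i_{[x]}\Bigr)\,[\rho_x]
\]
in the Grothendieck group of $\fpbar$-representations of $\Gal_\E$.
\end{mainThm}

Thus the mod $p$ form of the Langlands--Kottwitz prediction holds at pro-$p$ level, with no endoscopic terms. When $H^i_{[x]}=0$ for $i\ne d$, as in the torsion vanishing theorems of \cite{CS,DHKZ}, it determines the semisimplification of $H^d_{[x]}$ up to multiplicity.

\begin{Rem}
For unitary groups, and for the standard representations of other classical groups, Galois representations in characteristic zero come from transfer to general linear groups. Torsion classes were first treated by Scholze \cite{Sch}. Analogous results for general data of Hodge type, such as \cite{GK}, take the existence of Galois representations in characteristic zero as a hypothesis. The main new cases here are those in which $r_\mu$ involves a spin or half-spin representation. The closest earlier results are those of Taylor \cite{Tay} and Weissauer \cite{Wei} for $\mathrm{GSp}_4$, and of Kret--Shin \cite{KS1,KS2} for $\mathrm{GSp}_{2g}$ and $\mathrm{GSO}_{2g}$. Kret and Shin treat automorphic representations with a Steinberg component.
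\end{Rem}

\begin{Rem}
Our results fall short of the full conjecture of Buzzard--Gee \cite{BG}. We construct $r_\mu\circ\phi$, but not the parameter $\phi$ with values in the $L$-group, and we prove nothing at the places above $S$. Under their hypothesis, Kret and Shin obtain more on both points.
\end{Rem}

\subsection{Proof of the main results}
The basic fiber of the Igusa stack contains the Shimura set of an inner form $\I$ of $\G$ that is compact modulo center at infinity. Restricting modular forms to this fiber and applying a theorem of Scholze, we reduce Theorem \ref{Thm:Det} to the same statement for the completed Hecke algebra $\T_\I$. This extends an argument of Howe \cite{Howe} for modular curves.

We next construct non-negative test functions at $p$ whose endoscopic transfers vanish, as Fourier transforms of functions on the regular elliptic set. They play the role of the Euler--Poincar\'e functions in \cite{KS1}, and they detect a dense set of points of $\T_\I$. The idea of reaching all eigensystems from those with very ramified supercuspidal types goes back to Scholze \cite{SchLT}, Emerton--Pa\v sk\=unas \cite{EP} and Fintzen--Shin \cite{FS}. For these points, the trace formula of Kisin--Shin--Zhu \cite{KSZ} yields a multiple of the desired representation. As in \cite{Tay}, Hodge--Tate weights then allow us to divide by the multiplicity.

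One difficulty remains. Since strong multiplicity one is not available, this gives the correct characteristic polynomials only outside a finite set that depends on the point, and such information is lost in a $p$-adic limit. We show by a second moment argument that, for each fixed $v$, the points at which the characteristic polynomial is wrong have density zero. This suffices because the completed homology of $\I$ is free over an Iwasawa algebra.

\subsection{Organization of the paper}
Section \ref{Sec:Prelim} contains algebraic preliminaries. In Section \ref{Sec:JL} we pass from $\G$ to $\I$, and in Section \ref{Sec:Stab} we construct the test functions. Section \ref{Sec:Classical} produces Galois representations at classical points. Section \ref{Sec:Interp} contains the density arguments and the proofs of the main results.

\subsection{Notation and conventions}
We fix an isomorphism $\qpbar\simeq\mathbb C$ and write $C$ for the completion of $\qpbar$. Frobenius elements are geometric, and $\Gal_{\E,S}$ is the Galois group of the maximal extension of $\E$ unramified outside $S$.

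For a prime $q\notin S$, let $\mathcal H_q$ be the spherical Hecke algebra at $q$ over $\Z[1/q]$. A character $x$ of $\mathcal H_q$ has a Satake parameter $s_q(x)\in\widehat G\rtimes\Frob_q$. For a place $v\mid q$ of $\E$ of degree $f$, the Hecke polynomial $H_v\in\mathcal H_q[X]$ is characterized by
\[
x(H_v)=\det\bigl(X-q^{fd/2}\,r_\mu(s_q(x)^f)\bigr).
\]
We choose the sign of $\mu$ for which this is the polynomial in the congruence relation. We write $h_{v,j}\in\mathcal H_q$ for the sum of the $j$-th powers of its roots, so that $h_{v,0}=n$.

\section{Preliminaries}\label{Sec:Prelim}

\subsection{Iwasawa modules}
Let $U$ be a uniform pro-$p$ group, and let $U(k)=U^{p^k}$. The ring $\Lambda=\Z_p[[U]]$ is a Noetherian local domain of finite global dimension, so finitely generated $\Lambda$-modules have a rank. If such a module is torsion, then its $U(k)$-coinvariants have $\Z_p$-rank $o([U:U(k)])$. This is a theorem of Harris; see \cite{Har} and \cite[Theorem 2.1]{BLLS}. We need a twisted version.

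\begin{Lem}\label{Lem:Harris}
Let $N$ be a finitely generated $\Lambda$-module of rank $r$, let $V$ be a continuous finite-dimensional $\qpbar$-representation of $U$, and let $c\geq0$. Then
\[
\dim\,(N\otimes V\otimes\psi)_{U(k)}=(r\dim V+o(1))\,[U:U(k)]
\]
as $k\to\infty$, uniformly in the characters $\psi$ of $U(k)/U(k+c)$.
\end{Lem}

\begin{proof}
Let $V^\circ$ be a stable lattice in a model of $V$ over a finite extension of $\Q_p$. If $N$ is free, then so is $N\otimes V^\circ$, and the formula holds without an error term. Tensoring a finite free resolution with $V^\circ$ shows that $N\otimes V^\circ$ is torsion whenever $N$ is. In that case the space in question is a quotient of $(N\otimes V)_{U(k+c)}$, and Harris's theorem applies. In general there are maps $\Lambda^r\to N$ and $N\to\Lambda^r$ with torsion cokernels. By right exactness of coinvariants, the first gives the upper bound and the second gives the lower bound.
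\end{proof}

\subsection{Dividing by multiplicities}
We say that rational numbers $a_1,\dots,a_n$ are \emph{spread} if, for each $i$, the only nonempty subset $J\subset\{1,\dots,n\}$ with $a_i=|J|^{-1}\sum_{j\in J}a_j$ is $J=\{i\}$. In particular the $a_i$ are distinct.

\begin{Lem}\label{Lem:Divide}
Let $W$ be a vector space of dimension $mn$ over an algebraically closed field of characteristic zero. Let $M\subset\GL(W)$ be a reductive subgroup, not necessarily connected. Suppose that
\begin{enumerate}
\item the characteristic polynomial of each element of $M$ is an $m$-th power;
\item some cocharacter $h$ of $M$ has spread weights $a_1,\dots,a_n$ on $W$, each of multiplicity $m$.
\end{enumerate}
Then $W\simeq\rho^{\oplus m}$ for a representation $\rho$ of $M$.
\end{Lem}

\begin{proof}
Choose a Borel pair $T\subset B$ of $M^\circ$ such that $h$ factors through $T$. By (1), the weights of $T$ have multiplicities divisible by $m$. Hence the weight spaces of $T$ are the weight spaces $W_1,\dots,W_n$ of $h$.

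We claim that if $g\in N_M(T)$ preserves $W_i$, then it acts on $W_i$ by a scalar. Let $J$ be an orbit of $g$ on the set of weights. On $\bigoplus_{j\in J}W_j$ we have
\[
(gh(z))^{|J|}=z^{\sum_{j\in J}a_j}\,g^{|J|}.
\]
Since the weights are spread, for general $z$ no eigenvalue of $gh(z)$ on $W_i$ occurs on the sum of the other weight spaces. By (1), $g$ therefore has a single eigenvalue on $W_i$. A power of $g$ lies in $T$, so $g$ is semisimple, and the claim follows.

No weight of $T$ is the average of two others, so every irreducible $M^\circ$-constituent of $W$ is minuscule. Non-isomorphic minuscule representations have no weight in common, so each constituent $\sigma$ has multiplicity exactly $m$. Let $W_i$ be the highest weight space of the $\sigma$-isotypic part. The stabilizer $M_\sigma\subset M$ of $\sigma$ is generated by $M^\circ$ and by elements that normalize $(T,B)$ and preserve $W_i$. By the claim, the $M^\circ$-submodule generated by a line in $W_i$ is stable under $M_\sigma$, and its isomorphism class $\tilde\sigma$ does not depend on the line. We take $\rho=\bigoplus\mathrm{Ind}_{M_\sigma}^M\tilde\sigma$, with one summand for each $M$-orbit of constituents.
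\end{proof}

\section{Restriction to the basic Igusa variety}\label{Sec:JL}

\subsection{The definite group}
Let $b$ be the basic admissible class for $\G_{\Q_p}$, and let $G_b$ be its $\sigma$-centralizer. Let $\Ig^b$ be the Igusa variety of \cite[Section 4.3]{DHKZ}, at infinite level away from $p$. It is a torsor under a compact open subgroup of $G_b(\Q_p)\times\G(\A_f^p)$ over a central leaf, which has dimension zero by \cite[Section 8.7]{DHKZ}. Hence $\Ig^b$ is a profinite set, and its orbits under $G_b(\Q_p)\times\G(\A_f^p)$ are open. By \cite[Section 6.5]{DHKZ}, the stabilizer of a point is the group of tensor-preserving self-quasi-isogenies of the corresponding abelian variety.

Kisin, Madapusi Pera and Shin \cite{KMS} prove that the basic locus is nonempty, and they prove Tate's theorem with tensors. The latter identifies this stabilizer with $\I(\Q)$, where $\I$ is an inner form of $\G$ such that $\I(\mathbb R)$ is compact modulo center and
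\[
\I(\A_f)=G_b(\Q_p)\times\G(\A_f^p).
\]
We fix one orbit, and obtain an open and closed subset
\[
Y=\I(\Q)\backslash\I(\A_f)/K^p\subset\Ig^b/K^p.
\]
Let $\T_\I$ be the inverse limit of the images of $\T^S$ acting on the functions $Y/U\to\Z/p^m$, for $m\geq1$ and $U\subset\I(\Q_p)$ compact open.

\subsection{Comparison of Hecke algebras}

\begin{Prop}\label{Prop:Restrict}
Let $\mathcal V$ be an automorphic vector bundle, and let $s\in H^0(\Sh_{K,C},\mathcal V)$ be a nonzero eigenvector with eigensystem $x$. Then $x$ extends to a continuous homomorphism $\T_\I\to C$.
\end{Prop}

\begin{proof}
Let $\mathcal M$ be the basic local Shimura variety at infinite level over $C$. The Cartesian diagram of \cite{DHKZ} (see Section 4.5 there) gives a $G_b(\Q_p)$-torsor from $\Ig^b\times\mathcal M$ onto the basic locus of the Shimura variety at infinite level. It is $\G(\A_f)$-equivariant, and its composite with the Hodge--Tate period map $\pi_{\mathrm{HT}}$ factors through $\mathcal M$.

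The image of $Y\times\mathcal M$ in $\Sh^{\mathrm{an}}_{K,C}$ is open. It meets every connected component, because $\G(\A_f)$ acts transitively on the components at infinite level. Thus $s$ is nonzero on $Y\times\{z\}$ for some $z\in\mathcal M(C)$.

By \cite[Theorem 2.1.3]{CS}, the bundle $\mathcal V$ becomes a pullback along $\pi_{\mathrm{HT}}$ at infinite level, compatibly with the Hecke action away from $p$. A suitable coordinate of $s|_{Y\times\{z\}}$ is therefore a continuous function $F\colon Y\to C$ of supremum norm one with eigensystem $x$. Given $m$, the function $F$ is invariant modulo $p^m$ under some open subgroup $U$. If $t\in\T^S$ kills all functions $Y/U\to\Z/p^m$, it follows that $x(t)\in p^m\mathcal O_C$.
\end{proof}

\begin{Cor}\label{Cor:JL}
The identity of $\T^S$ extends to a continuous surjection $\T_\I\to\T(K^p)$.
\end{Cor}

\begin{proof}
Give $\T^S$ the weakest topology for which it acts continuously on the spaces of cuspidal sections of the powers of the Hodge line bundle, at all levels $K_pK^p$. Scholze's theorem \cite[Theorem 4.3.1]{Sch} (see also \cite{PS}) states that $\T^S\to\T(K^p)$ is continuous for this topology. These spaces are finite-dimensional and have bases of eigenvectors, so the result follows from Proposition \ref{Prop:Restrict}.
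\end{proof}

\section{Stabilizing functions at $p$}\label{Sec:Stab}

In this section $H$ is either $\G_{\Q_p}$ or $\I_{\Q_p}$, with Lie algebra $\mathfrak h$ and split center $A$. We fix non-degenerate invariant symmetric pairings on the two Lie algebras that correspond under the inner twist, and a character $\psi$ of $\Q_p$ with kernel $\Z_p$. We normalize Haar measures so that compact open subgroups have rational volume.

\subsection{Functions on the Lie algebra}
The two Lie algebras have the same Chevalley quotient $\chi\colon\mathfrak h\to\mathfrak c$. Elliptic maximal tori exist over $\Q_p$, and they transfer to all inner forms \cite[Section 10]{Kot86}. We can therefore fix a nonempty compact open subset $\Omega\subset\mathfrak c(\Q_p)$ whose points are images of regular elliptic elements of both Lie algebras. For $Z\in\chi^{-1}(\Omega)$ and $\varphi\in C_c^\infty(\mathfrak h)$, put
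\[
O_Z(\varphi)=\int_{H(\Q_p)/A(\Q_p)}\varphi(\mathrm{Ad}(g)Z)\,dg.
\]
This is a locally constant function of $Z$.

Choose a compact open subset $\Sigma\subset\chi^{-1}(\Omega)$ that meets every orbit in $\chi^{-1}(\Omega)$. Define $\varphi_H(Z)=1/O_Z(1_\Sigma)$ for $Z\in\Sigma$, and $\varphi_H(Z)=0$ otherwise. Then $\varphi_H$ takes non-negative rational values, and $O_Z(\varphi_H)=1$ for all $Z\in\chi^{-1}(\Omega)$.

If $T$ is the centralizer of such a $Z$, then $H^1(\Q_p,T)\to H^1(\Q_p,H)$ is surjective \cite[Lemma 10.2]{Kot86}. So the number of orbits in the stable class of $Z$ is the same for both groups. Hence $\varphi_\G$ and $\varphi_\I$ have the same stable orbital integrals.

\subsection{Functions on the group}
Choose a lattice $\mathcal L\subset\mathfrak h$, with dual lattice $\mathcal L^\perp$, and an integer $c$ such that $\varphi_H$ is a function on $p^{-c}\mathcal L^\perp/\mathcal L^\perp$. For large $k$, the group $U_{H,k}=\exp(p^k\mathcal L)$ is uniform, and $\exp$ induces an isomorphism $p^k\mathcal L/p^{k+c}\mathcal L\simeq U_{H,k}/U_{H,k+c}$. Each $Z\in p^{-c}\mathcal L^\perp/\mathcal L^\perp$ then defines a character
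\[
\psi_{Z,k}(\exp Z')=\psi\bigl(p^{-k}\langle Z,Z'\rangle\bigr)
\]
of $U_{H,k}$. Let $e_{Z,k}$ be the associated idempotent in the Hecke algebra, and set
\[
f_{H,k}=\sum_Z\varphi_H(Z)\,e_{Z,k}.
\]

\begin{Prop}\label{Prop:Stab}
For all large $k$ the following hold.
\begin{enumerate}
\item If $\varphi_H(Z)\neq0$, then $e_{Z,k}$ kills every representation that is parabolically induced from a proper parabolic subgroup.
\item The zero function is a transfer of $f_{H,k}$ to every endoscopic group of dimension less than $\dim H$.
\item The stable orbital integrals of $f_{\G,k}$ and $f_{\I,k}$ agree up to a nonzero constant.
\end{enumerate}
\end{Prop}

\begin{proof}
For (1), by Mackey's formula it is enough to show that $\psi_{Z,k}$ is nontrivial on $U_{H,k}\cap N$ whenever $N$ is the unipotent radical of a proper parabolic subgroup $P$. If it were trivial, then $Z+\mathcal L^\perp$ would meet $(\mathrm{Lie}\,N)^\perp=\mathrm{Lie}\,P$. This is impossible, as $Z+\mathcal L^\perp$ consists of regular elliptic elements.

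For (2), consider the following property of a function on $\mathfrak h$ or on $H(\Q_p)$: its strongly regular orbital integrals vanish on non-elliptic elements, and are constant on elliptic stable classes. This is equivalent to the vanishing of its transfers to all endoscopic groups of smaller dimension. Indeed, those transfers record the $\kappa$-orbital integrals on a maximal torus $T$ for the $\kappa$ represented by a non-central Galois-invariant element of $\widehat T$. If $T$ is elliptic these are the nontrivial $\kappa$, and otherwise they are all $\kappa$.

The function $\varphi_H$ has this property. By Waldspurger's theorem \cite{Wal} and the fundamental lemma \cite{Ngo}, endoscopic transfer on Lie algebras commutes with the Fourier transform up to a nonzero constant. So $\widehat\varphi_H$ has the property as well, and $\widehat\varphi_\G$ and $\widehat\varphi_\I$ have proportional stable orbital integrals. Now $f_{H,k}(\exp Z')$ is a positive constant times $\widehat\varphi_H(-p^{-k}Z')$. Since dilation and the exponential map respect both conjugacy and stable conjugacy, (2) and (3) follow.
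\end{proof}

\section{Galois representations at classical points}\label{Sec:Classical}

\subsection{The choice of weight}
The weights $\nu_1,\dots,\nu_n$ of $r_\mu$ form a single Weyl orbit, so they are the vertices of their convex hull. Let $\varrho$ be the half-sum of the positive roots of $\G$. For $\lambda$ outside a finite union of affine hyperplanes, the numbers $\langle\lambda+\varrho,\nu_i\rangle$ are therefore spread. We fix such a $\lambda$ that is dominant and regular, and we let $\xi$ be the algebraic representation of highest weight $\lambda$.

Let $\mathcal A$ be the space of $\I(\Q_p)$-smooth vectors in $C(Y,\Q_p)\otimes\xi$. This is the space of automorphic forms on $\I$ of tame level $K^p$ and weight $\xi$. The ring $\T_\I$ acts on it semisimply. For an eigensystem $x$ with eigenspace $\mathcal A[x]$, put
\[
m_k(x)=\tr(f_{\I,k}\mid\mathcal A[x])=\sum_Z\varphi_\I(Z)\dim e_{Z,k}\mathcal A[x]\geq0.
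\]
Let $\mathcal X_k$ be the finite set of $x$ with $m_k(x)>0$. It is nonempty for large $k$, since $U_{\I,k}$ then acts freely on $Y$. For the rest of this section we fix a large $k$.

Multiply $\varphi_\G$ by a positive integer so that it takes integer values, and set
\[
W=\bigoplus_Z\bigl(e_{Z,k}\,H^d_c(\Sh_{K^p,\overline\E},\xi)\bigr)^{\oplus\varphi_\G(Z)},
\]
where the cohomology is the direct limit over $K_p$. This is a finite-dimensional representation of $\Gal_\E$ with a commuting action of $\T^S$. It is unramified outside $S$ by \cite{LS}.

The cohomology of the Borel--Serre boundary is built from parabolically induced representations, so the idempotents that occur in $W$ kill it by Proposition \ref{Prop:Stab}(1). Since $\lambda$ is regular, the interior cohomology is concentrated in degree $d$, and it comes from cuspidal representations whose archimedean components lie in the discrete series packet $\Pi_\xi$; see \cite{LiS}. In particular, the trace of $f_{\G,k}$ on the alternating sum of the $H^i_c$ is computed by $(-1)^dW$.

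\subsection{Comparison of trace formulas}
We recall the main theorem of \cite{KSZ}. Let $q\notin S$, let $v\mid q$, and let $f$ be a test function on $\G(\A_f^q)$. For all large $j$,
\begin{equation}\label{Eq:KSZ}\sum_i(-1)^i\tr\bigl(\Frob_v^j\times f1_{K_q}\mid H^i_c(\Sh_{\overline\E},\xi)\bigr)=\sum_{\mathsf H}\iota(\G,\mathsf H)\,ST^{\mathsf H}_{\mathrm{ell}}(f^{\mathsf H}).
\end{equation}
The sum runs over elliptic endoscopic data, and $ST_{\mathrm{ell}}$ is the elliptic part of the stable trace formula. Away from $q$ and $\infty$, the function $f^{\mathsf H}$ is a transfer of $f$. When $\mathsf H$ is the quasi-split inner form $\G^\ast$, its component at $q$ is $h_{v,j}$, and its component at $\infty$ is a nonzero multiple of the sum of the pseudo-coefficients of the discrete series packet attached to $\xi$.

\begin{Prop}\label{Prop:Trace}
There is a positive rational number $\gamma$ such that, for every eigensystem $x$, every place $v$ not above $S$ and every $j\geq0$,
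\begin{equation}\label{Eq:Trace}
\tr\bigl(\Frob_v^j\mid W_{[x]}\bigr)=\gamma\sum_{y\sim x}m_k(y)\,y(h_{v,j}).
\end{equation}
Here $\sim$ denotes near equivalence.
\end{Prop}

\begin{proof}
The comparison follows \cite{KS1}. Let $h$ be a spherical Hecke operator away from $S\cup\{q\}$. Apply \eqref{Eq:KSZ} to the product of $f_{\G,k}$, $h$ and the idempotent of $K^p$. By Proposition \ref{Prop:Stab}(2), only the term for $\G^\ast$ survives.

The group $\I$ is anisotropic modulo center, so its trace formula has only elliptic terms. These are stabilized in \cite{Kot86,Lab}. Apply this to the trace of $f_{\I,k}\,h\,h_{v,j}$ on $\mathcal A$. Again only the term for $\G^\ast$ survives. By Proposition \ref{Prop:Stab}(3), and by the character identities between inner forms at $\infty$, the two test functions on $\G^\ast$ have proportional stable orbital integrals. Hence there is a constant $\gamma\neq0$, independent of $h$ and $j$, such that
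\[
\tr\bigl(\Frob_v^j\,h\mid W\bigr)=\gamma\sum_ym_k(y)\,y(h)\,y(h_{v,j})
\]
for all sufficiently large $j$. Both sides are finite linear combinations of sequences $j\mapsto\alpha^j$ with $\alpha\neq0$, so the identity holds for all $j\geq0$. Taking $j=0$ and $h=1$ gives $\dim W=\gamma n\sum_ym_k(y)$. Thus $\gamma$ is a positive rational number independent of $v$.

Only finitely many eigensystems occur in $W$ or in $\mathcal X_k$, and two that are not nearly equivalent differ at some prime other than $q$. We may therefore choose $h$ to act as the projector onto the class of $x$ on both sides.
\end{proof}

\begin{Lem}\label{Lem:Hodge}
Let $x\in\mathcal X_k$. At the place determined by $\E\subset\mathbb C\simeq\qpbar$, and with respect to this embedding, $W_{[x]}$ has exactly $n$ Hodge--Tate weights. They are spread and all have the same multiplicity.
\end{Lem}

\begin{proof}
By Faltings's dual BGG decomposition \cite{Fal} and the $p$-adic comparison theorem \cite{LLZ}, the graded pieces of the Hodge--Tate decomposition are indexed by the $\nu_i$. Up to a common sign and shift, the weights are the numbers $\langle\lambda+\varrho,\nu_i\rangle$. For each $i$, exactly one $\pi_\infty\in\Pi_\xi$ has relative Lie algebra cohomology of type $\nu_i$, and it is one-dimensional. It therefore suffices to show, for every $h\in\T^S\otimes\qpbar$, that
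\[
\sum_{\pi_f}m(\pi_\infty\otimes\pi_f)\,\tr\bigl(f_{\G,k}\,h\mid\pi_f^{K^p}\bigr)
\]
is independent of $\pi_\infty\in\Pi_\xi$, where $m(\cdot)$ is the cuspidal multiplicity.

Let $f_\infty$ be the difference of the pseudo-coefficients of two members of $\Pi_\xi$, and apply the trace formula for $\G$ to $f_\infty f_{\G,k}h$ at tame level $K^p$. By Proposition \ref{Prop:Stab}(1), only cuspidal representations contribute. As $\lambda$ is regular, the spectral side is the difference of the two sums above. The transfer to $\G^\ast$ vanishes at $\infty$, and the transfers to all other endoscopic groups vanish at $p$. So the difference is zero by the stabilization of the trace formula. In the proper case there are only elliptic terms, and we again use \cite{Kot86,Lab}. Otherwise we use Assumption \ref{Assump}.
\end{proof}

\begin{Prop}\label{Prop:Classical}
For every $x\in\mathcal X_k$ there is a continuous semisimple representation $\rho_x\colon\Gal_{\E,S}\to\GL_n(\qpbar)$ such that
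\begin{equation}\label{Eq:Average}
\tr\rho_x(\Frob_v^j)=\frac{\sum_{y\sim x}m_k(y)\,y(h_{v,j})}{\sum_{y\sim x}m_k(y)}
\end{equation}
for all $j\geq0$ and all $v$ not above $S$. The class of $W_{[x]}$ in the Grothendieck group is a rational multiple of that of $\rho_x$.
\end{Prop}

\begin{proof}
Let $W'$ be a direct sum of $n$ copies of the semisimplification of $W_{[x]}$, and put $m=\dim W_{[x]}$. For almost all $v$, all $y\sim x$ in $\mathcal X_k$ agree with $x$ at $v$. For such $v$, equation \eqref{Eq:Trace} shows that the characteristic polynomial of $\Frob_v$ on $W'$ is $x(H_v)^m$. By the Chebotarev density theorem, the Zariski closure $M$ of the image of $\Gal_\E$ in $\GL(W')$ satisfies condition (1) of Lemma \ref{Lem:Divide}. Over $C$, the Hodge--Tate cocharacter factors through $M$ by \cite{Sen}, and it satisfies condition (2) by Lemma \ref{Lem:Hodge}. Thus all multiplicities of irreducible constituents of $W'$ are divisible by $m$, and we may write $W'\simeq\rho_x^{\oplus m}$. Dividing \eqref{Eq:Trace} by its value at $j=0$ gives \eqref{Eq:Average}.
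\end{proof}

In particular $\det(X-\rho_x(\Frob_v))=x(H_v)$ for almost all $v$. Hence $\rho_x$ is independent of $k$ and depends only on the near equivalence class of $x$.

\section{Interpolation}\label{Sec:Interp}

\subsection{Densities}
Let $\mathbb P_k$ be the probability measure on $\mathcal X_k$ proportional to $m_k$. Let $U=U_{\I,k_0}$ with $k_0$ large, and let $\Lambda=\Z_p[[U]]$. Since $U$ acts freely on $Y$ with finitely many orbits, the module $\mathbf M=\Z_p[[Y]]$ of measures on $Y$ is finite free over $\Lambda$. The ring $\T_\I$ acts on it faithfully by $\Lambda$-linear maps.

\begin{Lem}\label{Lem:Density}
For $t\in\T_\I$ we have
\[
\lim_{k\to\infty}\mathbb P_k\{x:x(t)=0\}=\frac{\rk(\mathbf M/t\mathbf M)}{\rk\mathbf M}.
\]
If this limit equals $1$, then $t=0$.
\end{Lem}

\begin{proof}
The kernel of $t$ on $e_{Z,k}\mathcal A$ is dual to the $U_{\I,k}$-coinvariants of $(\mathbf M/t\mathbf M)\otimes\xi^\vee$, twisted by a character of $U_{\I,k}/U_{\I,k+c}$. Apply Lemma \ref{Lem:Harris} to $\mathbf M/t\mathbf M$ and to $\mathbf M$, and sum over $Z$ with weights $\varphi_\I(Z)$. This gives the formula. If the limit is $1$, then $t\mathbf M$ is a torsion submodule of a free module, and so it vanishes.
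\end{proof}

\begin{Lem}\label{Lem:Plancherel}
Let $q\notin S$ and let $\Delta\in\mathcal H_q$ be nonzero. Then $\mathbb P_k\{x:x(\Delta)=0\}\to0$.
\end{Lem}

\begin{proof}
By Lemma \ref{Lem:Density} we must show that $\mathbf M/\Delta\mathbf M$ is torsion. By Lemma \ref{Lem:Harris} with trivial coefficients, this amounts to showing that the kernel of $\Delta$ on $\mathbb C[Y/U(k)]$ has dimension $o(|Y/U(k)|)$.

For $h\in\mathcal H_q$, the trace of $h$ on this space is a sum over a finite set of elements of $\I(\Q)$ that can be chosen independently of $k$. For large $k$ only the identity contributes, so the normalized trace is $h(1)$. It follows that the normalized spectral measures of $\Delta^\ast\Delta$ converge weakly to the pushforward of the spherical Plancherel measure under $|\Delta|^2$. By Macdonald's formula \cite{Mac}, the Plancherel measure is absolutely continuous on the compact torus of unitary unramified characters. The zero set of $\Delta$ on this torus is null, so the limit has no atom at $0$. Therefore the masses at $0$ tend to zero.
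\end{proof}

\subsection{The determinant}

\begin{Thm}\label{Thm:Definite}
There is a continuous $n$-dimensional determinant $D$ of $\Gal_{\E,S}$ with values in $\T_\I$ such that $D(X-\Frob_v)=H_v(X)$ for every $v$ not above $S$.
\end{Thm}

\begin{proof}
For a finite subset $F\subset\bigcup_k\mathcal X_k$, let $\T_F$ be the image of $\T_\I$ in $\prod_{x\in F}\qpbar$. By Lemma \ref{Lem:Density}, an element of $\T_\I$ that vanishes on every $\mathcal X_k$ is zero. As $\T_\I$ is compact, it follows that $\T_\I=\varprojlim_F\T_F$. The characteristic polynomials of $\prod_{x\in F}\rho_x$ have coefficients in $\T_F$ at almost all Frobenius elements, and hence at all elements. By \cite[Corollary 1.14 and Example 2.32]{Che}, we obtain a continuous determinant $D$ over $\T_\I$ which specializes to that of $\rho_x$ at each $x$.

Fix a place $v$ of degree $f$ above a prime $q\notin S$, and put $P_v=D(X-\Frob_v)$. We will show that
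\begin{equation}\label{Eq:Goal}
\mathbb P_k\{x:x(P_v)\neq x(H_v)\}\longrightarrow0.
\end{equation}
Then Lemma \ref{Lem:Density}, applied to the coefficients of $P_v-H_v$, gives $P_v=H_v$.

For a monic polynomial $P\in\qpbar[X]$ of degree $n$, let $a_P\colon\qpbar\to\Z$ record the multiplicities of its roots, and put $Q(P)=\|a_P\|^2=\sum_za_P(z)^2$. We have $Q(P)\leq n^2$, and each condition $Q(P)\geq e$ is Zariski closed. Let $Q_0$ be the minimum of $Q(y(H_v))$ over all characters $y$ of $\mathcal H_q$. There is a nonzero $\Delta\in\mathcal H_q$ such that $Q(y(H_v))=Q_0$ whenever $y(\Delta)\neq0$.

We claim that $Q(x(P_v))\geq Q_0$ for all $x\in\mathcal X_k$. Write $\Frob_v=\sigma^f$, where $\sigma\in\Gal_{\Q,S}$ is a Frobenius element at $q$. By the Chebotarev density theorem, $\sigma$ is a limit of Frobenius elements $\sigma'$ at arbitrarily large primes which agree with $\sigma$ on the splitting field of $\G^\ast$. This field contains $\E$, so $\sigma'^f$ is a Frobenius element at a place $v'$ of degree $f$. Moreover, the minimum $Q_0$ is the same for $v'$ as for $v$. For all but finitely many $v'$, the characteristic polynomial of $\rho_x(\sigma'^f)$ is $x(H_{v'})$, which satisfies $Q\geq Q_0$. The claim follows by passing to the limit.

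Power sums determine multiplicities of roots. So \eqref{Eq:Average} says that $a_{x(P_v)}$ is the $\mathbb P_k$-average of $a_{y(H_v)}$ over the near equivalence class of $x$. Writing $\mathbb E_k$ for the expectation with respect to $\mathbb P_k$, we obtain
\begin{align*}
\mathbb E_k\bigl\|a_{x(H_v)}-a_{x(P_v)}\bigr\|^2
&=\mathbb E_k\,Q(x(H_v))-\mathbb E_k\,Q(x(P_v))\\
&\leq\mathbb E_k\bigl(Q(x(H_v))-Q_0\bigr)\\
&\leq n^2\,\mathbb P_k\{x:x(\Delta)=0\}.
\end{align*}
The right-hand side tends to zero by Lemma \ref{Lem:Plancherel}. The functions $a_{x(H_v)}$ and $a_{x(P_v)}$ take integer values, so their distance is at least $1$ unless they are equal. This proves \eqref{Eq:Goal}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{Thm:Det}]
Push forward the determinant of Theorem \ref{Thm:Definite} along the map of Corollary \ref{Cor:JL}. Uniqueness holds because Frobenius elements are dense and a determinant is determined by its characteristic polynomials.
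\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Eigen}]
A continuous determinant with values in a finite field or a finite extension of $\Q_p$ comes from a continuous semisimple representation \cite{Che}. So it suffices to show that $x$ extends continuously to $\T_\I$. For sections of automorphic vector bundles this is Proposition \ref{Prop:Restrict}.

In the remaining case, let $V^\circ$ be a $K_p$-stable model of $V$ that is finitely generated over $\Z_p$. By the Hochschild--Serre spectral sequence, $H^i_c(\Sh_{K,\overline\E},V^\circ/p^m)$ has a filtration with at most $2d+1$ graded pieces. Each piece is a finite subquotient of the continuous $K_p$-cohomology of a finite sum of the groups $\widetilde H^j_c(\Z/p^{m'})$. Each is therefore killed by the preimage $J\subset\T^S$ of some open ideal of $\T(K^p)$, and $J^{2d+1}$ kills the whole group. Since the exponent does not depend on $m$, the eigensystem $x$ is continuous on $\T(K^p)$, and hence on $\T_\I$.
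\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Euler}]
Take $k$ so large that $U_{\G,k}\subset K_p$. Each $e_{Z,k}H^\ast_c(\Sh_{K^p,\overline\E},\xi)$ is the cohomology of $\Sh_{K,\overline\E}$ with coefficients in a finite-dimensional representation of $K_p$, induced from a twist of $\xi$ by a character of $U_{\G,k}$. Since $K_p$ is pro-$p$, the reduction of a stable lattice in this representation is an iterated extension of trivial representations. Hence $(-1)^d\sum_i(-1)^i[H^i_{[x]}]$ is a positive rational multiple of the reduction of $\sum_{[y]}[W_{[y]}]$. Here the sum runs over the near equivalence classes in characteristic zero whose reduction is nearly equivalent to $x$.

By \eqref{Eq:Trace} with $j=0$, every class with $W_{[y]}\neq0$ meets $\mathcal X_k$. By Proposition \ref{Prop:Classical}, each $[W_{[y]}]$ is then a rational multiple of $[\rho_y]$. The semisimplified reduction of $\rho_y$ is $\rho_x$, by the theorems of Chebotarev and Brauer--Nesbitt. So the alternating sum is a rational multiple of $[\rho_x]$, and comparing dimensions gives the formula.
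\end{proof}

\end{document}
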